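\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\SA}{{\mathcal{A}}}
\newcommand{\SD}{{\mathcal{D}}}
\newcommand{\SE}{{\mathcal{E}}}
\newcommand{\SK}{{\mathcal{K}}}
\newcommand{\SL}{{\mathcal{L}}}
\newcommand{\SO}{{\mathcal{O}}}
\newcommand{\SP}{{\mathcal{P}}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Ad}{\mathbb{A}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\Fr}{\operatorname{Fr}}
\newcommand{\op}{\operatorname}
\newcommand{\wh}{\widehat}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
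\newtheorem{remark}[proposition]{Remark}

\numberwithin{equation}{section}

\title[Mostow rigidity for moduli spaces of shtukas]{Mostow rigidity for projective moduli spaces of shtukas}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{document}

\begin{abstract}
Let $X$ be a smooth projective curve over a finite field, and let $D$ be a central division algebra over its function field. We prove an analogue of Mostow's rigidity theorem for the projective moduli spaces of $D$-shtukas with any number of simple zeros and poles in general position, and with arbitrary level structure. Every birational map between two such spaces is an isomorphism, and it identifies the universal shtukas up to the following operations: (1) an isomorphism of the curves that matches the legs, (2) duality, (3) tensor product with a shtuka of rank one and (4) isogeny. In particular, the function field of the moduli space determines the finite field, the curve, the legs and, up to passing to the opposite algebra, $D$.
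\end{abstract}

\maketitle

\section{Introduction}

A shtuka on a curve $X$ over $\FF_q$ is a vector bundle together with an isomorphism to its Frobenius twist, defined away from finitely many points called the legs. Shtukas were introduced by Drinfeld \cite{Dr87}, and their moduli spaces play the role of Shimura varieties over the function field $F$ of $X$; see \cite{Laf97}, \cite{Va04}, \cite{YZ17}. The counterparts of the compact Shimura varieties are obtained by letting a sufficiently ramified division algebra $D$ over $F$ act on the bundle \cite{Laf97}, \cite{Ng06}, \cite{Lau07}, \cite{CKP25}. If $D$ has degree $n$ and there are $r$ legs, each of them a simple zero or a simple pole, then the moduli space is smooth of dimension $r(n-1)$. It is the analogue of a compact quotient of a product of $r$ complex balls by an irreducible lattice.

By Mostow's theorem \cite{Mo73}, a compact irreducible locally symmetric space of noncompact type and real dimension at least three determines the Lie group and the lattice from which it was built, and its equivalences come from isomorphisms of Lie groups. For varieties uniformized by the Drinfeld half-space there are rigidity theorems due to Mustafin \cite{Mu78} and to Ishida and Kato \cite{IK98}; the automorphisms of the half-space itself were computed by Berkovich \cite{Be95}. All these results use a universal covering. No such uniformization is available for a general moduli space of shtukas and, as far as we are aware, it was not known whether the space determines even the curve $X$.

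We solve this rigidity problem for the projective moduli spaces with simple zeros and poles. Let $k$ be an algebraically closed field containing $\FF_q$. We take legs $x_1,\ldots,x_r\in X(k)$ whose Frobenius orbits are infinite and pairwise disjoint; for instance, $(x_1,\ldots,x_r)$ can be a geometric generic point of $X^r$. A sign $\epsilon_i=\pm1$ records whether $x_i$ is a zero or a pole. By a \emph{shtuka variety} we mean a connected projective $k$-variety $M$ with an \'etale morphism to the corresponding stack of shtukas, so all levels are allowed. The definitions are recalled in Section \ref{section:moduli}. Our main result is the following (see Theorem \ref{thm:main}):

\begin{theorem}\label{thm:intro}
Let $M$ and $M'$ be shtuka varieties over $k$, attached to the data $(X/\FF_q,D,x_i,\epsilon_i)$ and $(X'/\FF_{q'},D',x'_i,\epsilon'_i)$, with universal shtukas $\SE$ and $\SE'$. Let $\Psi:M\dashrightarrow M'$ be a birational map. Then $\Psi$ is an isomorphism, $q=q'$, $n=n'$ and $r=r'$. After renumbering the legs, and replacing $\SE'$ by its dual if necessary, there exist
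\begin{itemize}
\item an isomorphism $\sigma:X\longrightarrow X'$ over $\FF_q$ with $\sigma(x_i)=x_i'$ for all $i$,
\item an isomorphism of $F$-algebras $D\cong\sigma^*D'$, and
\item a shtuka $\SL$ of rank one over $M$,
\end{itemize}
such that $(\sigma\times\Psi)^*\SE'$ is isogenous to $\SE\otimes\SL$. If $n\ge3$, then $\epsilon_i=\epsilon_i'$ for all $i$, and $\SL$ has no legs.
\end{theorem}

There is no restriction on the characteristic, on $q$ or on the genus. The role of the lattice is played by the adelic monodromy representation
$$\rho:\pi_1(M)\longrightarrow (D\otimes_F\Ad)^\times$$
of $\SE$, where $\Ad$ is the ring of ad\`eles of $F$. In these terms we obtain the following (see Corollary \ref{cor:main}):

\begin{corollary}\label{cor:intro}
The $k$-algebra $k(M)$ determines $q$, the curve $X/\FF_q$ with its set of legs, and the pair $\{D,D^{\op{op}}\}$. In the situation of Theorem \ref{thm:intro}, there are an element $g\in (D\otimes_F\Ad)^\times$ and a character $\chi:\pi_1(M)\longrightarrow\Ad^\times$ such that
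$$\rho'\circ\Psi_*\,=\,\chi\cdot g\rho g^{-1}\,.$$
\end{corollary}

The proof recovers the universal shtuka from the cotangent bundle of $M$. Near each point, $M$ has a formal period map to a product of $r$ projective spaces. This is a product version of the Frobenius-projective structures of Hoshi \cite{Ho20} and Wakabayashi \cite{Wa20}; for period maps of local shtukas see \cite{Ha11}. The main step is the following statement (see Theorem \ref{thm:period}), which may be compared with Klingler's uniqueness theorem for flat structures on Hermitian locally symmetric manifolds \cite{Kl01}.

\begin{theorem}\label{thm:periodIntro}
The formal period maps of a shtuka variety $M$ depend only on the variety $M$, up to a permutation of the factors and projective transformations of each factor.
\end{theorem}

This is not a local statement, because a change of coordinates such as $z\mapsto z+z^{p^a}$ has derivative equal to the identity. In Section \ref{section:period} we use positivity to exclude the changes of coordinates that mix different legs. In Section \ref{section:tensors} we prove a vanishing theorem that excludes the remaining ones. Theorem \ref{thm:periodIntro} yields the endomorphism bundle of $\SE$ at all the Frobenius preimages of a leg. These points are Zariski dense in the curve, and in Section \ref{section:rigidity} we use them to reconstruct the curve and the shtuka.

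\section{Moduli spaces of shtukas}\label{section:moduli}

Throughout, $k$ is an algebraically closed field of characteristic $p>0$. If $Q$ is a power of $p$ and $V$ is a sheaf on a $k$-scheme, then $V^{(Q)}$ denotes the pullback of $V$ by the absolute Frobenius morphism $f\mapsto f^Q$. The projective bundle $\PP(V)$ parametrizes lines in $V$, and $\equiv$ denotes numerical equivalence.

A vector bundle $V$ on a smooth projective variety of dimension $d$ is \emph{numerically flat} if $V$ and $V^\vee$ are nef or, equivalently, if $V$ is nef and $c_1(V)\equiv0$. We shall use the following facts.
\begin{itemize}
\item Quotients, extensions, pullbacks and tensor products of nef bundles are nef \cite{Ba71}.
\item If $V'$ is a coherent quotient of a nef bundle, and $\alpha$ is a product of $d-1$ nef divisor classes, then $c_1(V')\cdot\alpha\ge0$.
\item All Chern classes of positive degree of a numerically flat bundle are numerically trivial \cite[Theorem 4.1 and Proposition 5.1]{Lan11}.
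\end{itemize}

Let $X$ be a smooth projective geometrically connected curve over $\FF_q\subset k$, with function field $F$. Let $D$ be a central division algebra over $F$ of dimension $n^2$, where $n\ge2$, and let $\SD$ be a maximal $\SO_X$-order in $D$. Denote by $X^\circ\subset X$ the open subset where $\SD$ is an Azumaya algebra.

For a $k$-scheme $S$ we write $X\times S=X\times_{\FF_q}S$. For a sheaf $\SE$ on $X\times S$, put ${}^\tau\SE=(\op{id}\times\Fr_S)^*\SE$, where $\Fr_S$ is the absolute $q$-Frobenius. Given $y\in X(k)$, let $\SE_y$ be the restriction of $\SE$ to $\{y\}\times S$, and put $\tau y=y\circ\Fr_{\op{Spec}k}$. Then $\tau$ is a permutation of $X(k)$, and
\begin{equation}\label{eq:twist}
({}^\tau\SE)_{\tau y}\,=\,(\SE_y)^{(q)}\,.
\end{equation}

Fix $r\ge2$, signs $\epsilon_1,\ldots,\epsilon_r\in\{\pm1\}$ with sum zero, and points $x_1,\ldots,x_r\in X(k)$. We always assume that
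\begin{equation}\label{eq:general}
\text{the points $\tau^mx_i$, for $m\in\ZZ$ and $1\le i\le r$, are pairwise distinct.}
\end{equation}
In particular, they all lie over the generic point of $X$. A \emph{$\SD$-shtuka} over $S$ is a locally free right $\SD\boxtimes\SO_S$-module $\SE$ of rank one, with a $\SD$-linear isomorphism
$$\varphi:{}^\tau\SE\longrightarrow\SE$$
on the complement of the divisors $\{x_i\}\times S$, subject to the following condition. Near $\{x_i\}\times S$, the map $\varphi^{\epsilon_i}$ extends to a homomorphism whose cokernel is a vector bundle of rank $n$ on $\{x_i\}\times S$.

The dual of $\SE$ is a $\SD^{\op{op}}$-shtuka with signs $-\epsilon_i$. A \emph{shtuka of rank one} is a line bundle $\SL$ on $X\times S$ with an isomorphism ${}^\tau\SL(\sum a_ix_i)\cong\SL$ for some integers $a_i$; it has no legs if all $a_i$ vanish. An \emph{isogeny} is an isomorphism over $U\times S$, for a dense open subset $U\subset X$, which commutes with $\varphi$ and is generically $D$-linear.

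The $\SD$-shtukas form a smooth Deligne--Mumford stack of dimension $r(n-1)$ over $k$ \cite{Laf97}, \cite{Ng06}. A \emph{shtuka variety} is a connected projective $k$-variety $M$ together with a $\SD$-shtuka $\SE$ over $M$ whose classifying morphism is \'etale. By Lau's criterion \cite{Lau07}, the components of the stack are proper provided that
$$\sum_{v}\{m\cdot\op{inv}_v(D)\}\,>\,r/2\qquad\text{for } 0<m<n\,,$$
where $v$ runs over the places of $F$ and $\{\cdot\}\in[0,1)$ is the fractional part. In that case the connected components of the moduli spaces with sufficiently deep level structure are shtuka varieties, and so are their connected finite \'etale covers.

Let $(M,\SE)$ be a shtuka variety, and put $\SA=\End_{\SD}(\SE)$. This is a vector bundle on $X\times M$, and an Azumaya algebra of degree $n$ over $X^\circ\times M$.

\begin{lemma}\label{lemma:flat}
Let $y\in X^\circ(k)$, and suppose that $\tau^ly$ is not a leg for any $l\ge1$. Then $\SE_y$ and $\SA_y$ are numerically flat.
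\end{lemma}

\begin{proof}
There is an ample line bundle $L$ on $M$ such that $\SE_w\otimes L$ and $\SE_w^\vee\otimes L$ are globally generated for every $w\in X(k)$. By \eqref{eq:twist} we have $\SE_y^{(q^l)}\cong\SE_{\tau^ly}$ for all $l\geq 0$. So every quotient line bundle of the pullback of $\SE_y$ or $\SE_y^\vee$ to a smooth projective curve $C$ has degree at least $-q^{-l}L\cdot C$ for all $l$. Hence $\SE_y$ is numerically flat. The bundle $\SA_y$ is a direct summand of $\SE_y\otimes\SE_y^\vee$.
\end{proof}

Choose an isomorphism of the fiber of $\SD$ at $x_i$ with the matrix algebra $\op{Mat}_n(k)$, and transport it by Frobenius to all the points $\tau^mx_i$. By Morita equivalence, $\SE_{\tau^mx_i}$ is the direct sum of $n$ copies of a vector bundle of rank $n$. Let $E_{i,m}$ be this bundle if $\epsilon_i=1$, and its dual if $\epsilon_i=-1$. Thus $\End(E_{i,m})$ is $\SA_{\tau^mx_i}$ in the first case, and the opposite algebra in the second. By \eqref{eq:twist} and \eqref{eq:general}, the map $\varphi$ identifies $E_{i,m-1}^{(q)}$ with $E_{i,m}$ for $m\ne0$. We put
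\begin{equation}\label{eq:H}
H_i\,=\,E_{i,-1}^{(q)}\,=\,E_{i,-m}^{(q^m)}\qquad(m\ge1)\,.
\end{equation}

The restriction of $\varphi^{\epsilon_i}$ to the leg, transposed if $\epsilon_i=-1$, is a homomorphism $H_i\longrightarrow E_{i,0}$ of constant rank $n-1$. A local parameter at $x_i$ identifies its kernel with its cokernel. So there are a line bundle $A_i$, a vector bundle $B_i$ of rank $n-1$ and exact sequences
\begin{equation}\label{eq:seq}
0\to A_i\to H_i\to B_i\to0\,,\qquad 0\to B_i\to E_{i,0}\to A_i\to0\,.
\end{equation}
Put $h_i=c_1(A_i)$. By Lemma \ref{lemma:flat}, $E_{i,0}$ is numerically flat. Therefore $A_i$ and $B_i^\vee$ are nef, and $c(B_i)\equiv(1+h_i)^{-1}$. In particular,
\begin{equation}\label{eq:chern}
c_1(B_i)\equiv-h_i\,,\qquad c_1(H_i)\equiv0\,,\qquad h_i^n\equiv0\,.
\end{equation}
Chern classes of this kind are studied in much greater generality in \cite{FYZ26}. The next proof uses the map to a Grassmannian defined by a level structure, as in the usual construction of the moduli spaces (cf.\ \cite{Va04}).

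\begin{proposition}\label{prop:ample}
The class $h=h_1+\cdots+h_r$ is ample.
\end{proposition}

\begin{proof}
Let $\pi:X\times M\longrightarrow M$ be the projection, and put $\lambda=c_1(R\pi_*\SE)$. By base change, $c_1(R\pi_*{}^\tau\SE)=q\lambda$. The cokernel of $\varphi^{\epsilon_i}$ at $x_i$ is $(A_i^{\epsilon_i})^{\oplus n}$. Hence $\lambda-q\lambda=nh$, and it suffices to show that $-\lambda$ is ample.

For an effective divisor $\Delta$ of large degree on $X$, the sheaf $W_\Delta=\pi_*\SE(\Delta)$ is locally free and commutes with base change. The numerical class of $c_1(\SE_y)$ does not depend on $y$, so it is zero by Lemma \ref{lemma:flat}. Thus $c_1(W_\Delta)\equiv\lambda$. If $\Delta'$ is an effective divisor on $X$ of sufficiently large degree, then $W_\Delta$ is a subbundle of $\pi_*(\SE(\Delta)|_{\Delta'\times M})$. As $\Delta'$ contains no leg, $\varphi$ identifies the latter bundle with its Frobenius pullback. By Lang's theorem it becomes trivial on a finite \'etale cover of $M$. On this cover $\det W_\Delta^\vee$ is globally generated. So it remains to show that $\lambda\cdot C\ne0$ for every curve $C\subset M$.

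Suppose that $\lambda\cdot C=0$. Choose $\Delta$ such that $\pi^*W_\Delta\longrightarrow\SE(\Delta)$ is surjective, with kernel $\SK$. Then choose an effective divisor $\Delta_1$ such that $\SK(\Delta_1)$ is globally generated, with vanishing $H^1$, on all fibers of $\pi$. After replacing $C$ by a smooth finite cover, $W_\Delta|_C$ and $W_{\Delta+\Delta_1}|_C$ are subbundles of degree zero of trivial bundles, so they are trivial. The multiplication map
$$W_\Delta|_C\otimes H^0(X,\SO_X(\Delta_1))\longrightarrow W_{\Delta+\Delta_1}|_C$$
is then constant, and its kernel generates $\SK(\Delta_1)|_{X\times C}$. Hence $\SE|_{X\times C}$ is pulled back from $X_k$. Since $C$ is projective, the action of $\SD$ and the map $\varphi$ are also constant along $C$. This is impossible, because the classifying morphism of $\SE$ is \'etale.
\end{proof}

As $\dim M=r(n-1)$, Proposition \ref{prop:ample} and \eqref{eq:chern} show that $\prod_ih_i^{n-1}>0$. So the products of nef classes $\alpha_i=h_i^{n-2}\prod_{j\ne i}h_j^{n-1}$ satisfy
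\begin{equation}\label{eq:alpha}
h_i\cdot\alpha_i>0\,,\qquad h_j\cdot\alpha_i=0\quad\text{for } j\ne i\,.
\end{equation}

\section{Period maps and the splitting of the cotangent bundle}\label{section:period}

Let $Q$ be a power of $p$, and let $V_0,V_1,\ldots$ be vector bundles on a smooth variety $N$ with isomorphisms $V_m\cong V_{m+1}^{(Q)}$; see \cite{Gi75}. If two morphisms $S\longrightarrow N$ agree modulo a nilpotent ideal, then their compositions with a high power of Frobenius are equal. So the two pullbacks of $V_0$ are canonically isomorphic. We call this isomorphism \emph{parallel transport}. In particular, $V_0$ is canonically trivial on the formal completion $\wh N_z$ at any point $z\in N(k)$. A section, or a subbundle, over $\wh N_z$ is \emph{parallel} if it is constant in this trivialization.

\begin{lemma}\label{lemma:descent}
If a section, or a line subbundle, of $V_0$ is parallel on $\wh N_z$ for some $z$, then for every $m$ it is the pullback of a unique section, or line subbundle, of $V_m$.
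\end{lemma}

\begin{proof}
Use a local frame of $V_0$ pulled back from $V_m$. The parallel frames of $V_0$ are the pullbacks of the parallel frames of $V_m$. So the coordinates of the section, or the affine coordinates of the line, are $Q^m$-th powers in $\wh\SO_{N,z}$. A rational function with zero differential is a $p$-th power. Hence, by induction, these coordinates are $Q^m$-th powers in $k(N)$. Their roots define the required object, which is regular because $N$ is normal.
\end{proof}

By \eqref{eq:H}, this applies to $H_i$. For $z\in M(k)$, the subbundle $A_i\subset H_i$ therefore defines a \emph{period map}
$$u_{i,z}:\wh M_z\longrightarrow\PP(H_{i,z})\,.$$
Put $T_i=\Hom(A_i,B_i)$ and $\Omega_i=T_i^\vee=A_i\otimes B_i^\vee$.

\begin{proposition}\label{prop:KS}
The map $u_z=(u_{1,z},\ldots,u_{r,z})$ identifies $\wh M_z$ with the completion of $\prod_i\PP(H_{i,z})$ at the point $(A_{i,z})_i$. Its differential gives a decomposition
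$$\Omega_M\,=\,\Omega_1\oplus\cdots\oplus\Omega_r\,.$$
Each $\Omega_i$ is nef, $c_1(\Omega_i)\equiv nh_i$, and $K_M$ is ample.
\end{proposition}

\begin{proof}
The first two assertions are the standard deformation theory of shtukas. For a deformation of the shtuka at $z$ over the dual numbers, ${}^\tau\SE$ is the constant deformation, because Frobenius factors through the closed point. The pair $(\SE,\varphi)$ is the modification of ${}^\tau\SE$ determined by the lines $A_i\subset H_i$, and these lines can be deformed arbitrarily. So the differential of $u_z$ is bijective, and both sides are formally smooth. The remaining assertions follow from \eqref{eq:seq}, \eqref{eq:chern} and Proposition \ref{prop:ample}.
\end{proof}

\begin{corollary}\label{cor:birational}
Every birational map between shtuka varieties is an isomorphism.
\end{corollary}

\begin{proof}
The map and its inverse are defined outside closed subsets of codimension at least two. By Hartogs' theorem they identify the pluricanonical rings. As the canonical bundles are ample, each variety is the $\op{Proj}$ of its pluricanonical ring.
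\end{proof}

The period maps vary algebraically with $z$ in the following sense. For any $k$-algebra $\Lambda$ and any $z\in M(\Lambda)$, parallel transport defines a map $u_{i,z}$ from the completion of $M_\Lambda$ along $z$ to $\PP(z^*H_i)$. This construction commutes with change of $\Lambda$, and it has the following two properties.
\begin{enumerate}
\item[(P1)] In local frames and coordinates, the Taylor coefficients of $u_z$ are regular functions of $z$. As $M$ is reduced, an algebraic identity among them that holds at all $k$-points holds at all $\Lambda$-points.
\item[(P2)] Let $\Lambda$ be a local Artin algebra, and let $\tilde z\in M(\Lambda)$ reduce to $z\in M(k)$. After parallel transport, $u_{\tilde z}$ is the same formal map as $u_z$. Its Taylor coefficients are obtained by expanding $u_z$ about $\tilde z$.
\end{enumerate}
Here (P1) is obtained from the universal point of an affine open subset of $M$, and (P2) is the transitivity of parallel transport.

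By Corollary \ref{cor:birational}, we have to compare two structures of shtuka variety on a single variety $M$. For the rest of this section we fix a second structure, whose data are marked with a prime. We do not assume that $q=q'$.

\begin{lemma}\label{lemma:hom}
Suppose that there is a nonzero homomorphism $\Omega_i\longrightarrow(\Omega_j')^{(p^a)}$ for some $a\ge0$. If $\alpha$ is a product of $\dim M-1$ nef classes with $h_j'\cdot\alpha=0$, then $h_i\cdot\alpha=0$. The same holds with the two structures interchanged.
\end{lemma}

\begin{proof}
Let $V$ be the image, and let $s\ge1$ be its rank. The sheaf $V\otimes A_i^{-1}$ is a quotient of the nef bundle $B_i^\vee$, and the cokernel of the homomorphism is a quotient of the nef bundle $(\Omega'_j)^{(p^a)}$. Therefore
$$0\,\le\, s\,h_i\cdot\alpha\,\le\, c_1(V)\cdot\alpha\,\le\, p^an'\,h_j'\cdot\alpha\,=\,0\,.\qedhere$$
\end{proof}

\begin{lemma}\label{lemma:splitting}
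We have $r=r'$ and $n=n'$. After renumbering the legs, $\Omega_i=\Omega_i'$ as subbundles of $\Omega_M$, and $h_i\equiv h_i'$ for all $i$.
\end{lemma}

\begin{proof}
Consider the components of the identity map of $\Omega_M$ with respect to the two decompositions. Suppose that $\Omega_i\longrightarrow\Omega_j'$ and $\Omega_j'\longrightarrow\Omega_l$ are both nonzero. If $l\ne i$, then $h_l\cdot\alpha_i=0$, and two applications of Lemma \ref{lemma:hom} give $h_i\cdot\alpha_i=0$. This contradicts \eqref{eq:alpha}. Hence $\Omega_j'\subset\Omega_i$ whenever $\Omega_i\longrightarrow\Omega_j'$ is nonzero. In that case $\Omega'_j\longrightarrow\Omega_i$ is nonzero, so by symmetry $\Omega_i\subset\Omega_j'$. Thus the two decompositions coincide, and the other assertions follow by taking ranks and first Chern classes.
\end{proof}

For $z\in M(k)$, put $f_z=u_z'\circ u_z^{-1}$, and let $f_{i,z}$ be its component with values in $\PP(H'_{i,z})$. Let $z_j$ denote a system of $n-1$ affine coordinates on $\PP(H_{j,z})$ centered at $A_{j,z}$.

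\begin{proposition}\label{prop:product}
For all $z$ and $i$, the map $f_{i,z}$ depends only on $z_i$.
\end{proposition}

\begin{proof}
We show by induction on $a$ that, for every $z$, the coordinates of $f_{i,z}$ are power series in $z_i$ and in the $p^a$-th powers of the coordinates $z_j$ with $j\ne i$. For $a=0$ there is nothing to prove.

Assume the statement for $a$, and let $j\ne i$. The coefficients of the $p^a$-th powers of the coordinates $z_j$ form a linear map from the fiber of $\Omega_i'$ at $z$ to the fiber of $\Omega_j^{(p^a)}$. It does not depend on the choice of coordinates. By (P1), these maps define a homomorphism $\Omega_i'\longrightarrow\Omega_j^{(p^a)}$. It vanishes by Lemma \ref{lemma:hom}, since $h_j\cdot\alpha_i=0$ and $h_i'\cdot\alpha_i>0$. So these coefficients vanish at all Artinian points of $M$. By (P2), the partial derivatives of $f_{i,z}$ with respect to the variables $z_j^{p^a}$ vanish identically. This is the statement for $a+1$.
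\end{proof}

\section{Tensors that depend on a single leg}\label{section:tensors}

Put $G=\PGL_n$ and $P=\PP^{n-1}$. A $G$-equivariant vector bundle $W$ on $P$ defines a vector bundle on $\PP(H_i)$. Let $W_i$ be its pullback to $M$ by the section $A_i$. For example, the tangent bundle of $P$ gives $T_i$. On $\wh M_z$, parallel transport identifies $W_i$ with the pullback by $u_{i,z}$ of the corresponding bundle on $\PP(H_{i,z})$. We say that a section of $W_i$ is \emph{basic} if, for every $z\in M(k)$, its restriction to $\wh M_z$ is the pullback of a formal section by $u_{i,z}$.

The aim of this section is to show that basic sections vanish, under a mild condition on $W$. We first study the subvarieties of $M$ which contain the formal leaves
$$\Phi_{i,z}\,=\,u_{i,z}^{-1}(A_{i,z})\,\subset\,\wh M_z\,.$$
The following lemma is a version of Bott's vanishing theorem \cite{Bo70}.

\begin{lemma}\label{lemma:bott}
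Let $Y\subset M$ be an irreducible closed subvariety which contains $\Phi_{i,z}$ for general $z\in Y$. Then $h_j^{n-1}\cdot h^{\dim Y-n+1}\cdot Y>0$ for every $j\ne i$.
\end{lemma}

\begin{proof}
Put $e=(r-1)(n-1)$. By Proposition \ref{prop:ample}, some intersection number
$$c\,=\,h_i^a\cdot\prod_{j\ne i}h_j^{b_j}\cdot Y$$
is positive, and $b_j\le n-1$ by \eqref{eq:chern}. As all the classes are nef, it suffices to show that $b=\sum_{j\neq i} b_j$ is at least $e$.

The inclusion $A_i\subset E_{i,-m}^{(q^m)}$ defines a finite injective morphism $\gamma:M\longrightarrow\PP(E_{i,-m})$ which lifts the $q^m$-Frobenius of $M$. It is semilinear for an automorphism of $k$, which does not affect intersection numbers. The scheme-theoretic fiber of $\gamma$ through $z$ is the subscheme of $\Phi_{i,z}$ defined by the $q^m$-th powers of the coordinates. It has length $q^{me}$, and it is contained in $Y$ for general $z\in Y$. So $Y\longrightarrow\gamma(Y)$ has degree $q^{me}$. The line bundles $A_i$ and $A_j^{q^m}$ are pullbacks by $\gamma$. By the projection formula, $q^{me}$ divides $q^{mb}c$ for every $m$. Hence $b\ge e$.
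\end{proof}

In the next two statements, $N$ is a smooth connected projective variety of dimension $d$. Degrees are computed with a fixed ample class $\eta$. We are given a morphism $\nu:N\longrightarrow M$ and an index $j$ such that
\begin{equation}\label{eq:dominant}
\nu^*h_j^{n-1}\cdot\eta^{d-n+1}\,>\,0\,.
\end{equation}
We write $A$, $B$, $H$ and $E_m$ for the pullbacks of $A_j$, $B_j$, $H_j$ and $E_{j,m}$.

\begin{lemma}\label{lemma:negative}
For $e,s\ge1$, every subsheaf of rank one of $\Sym^e(B^{\oplus s})$ has negative degree.
\end{lemma}

\begin{proof}
We first show that every nonzero subsheaf $V\subset B^{(p^a)}$ has negative degree. Suppose that $\deg V\ge0$. We may assume that $V$ is saturated. Then $E_0^{(p^a)}/V$ is torsion free, of rank $l\le n-1$ and degree at most zero, and it surjects onto $A^{p^a}$. On a smooth projective alteration $N_1$ of $N$ \cite{dJ96}, it defines a quotient bundle $V_1$ of $E_0^{(p^a)}$ which surjects onto $A^{p^a}$. The bundle $V_1$ is nef, and $c_1(V_1)\cdot\eta^{d-1}\le0$. Since $\eta$ is nef and big on $N_1$, the nef class $c_1(V_1)$ is numerically trivial. So $V_1$ is numerically flat. The kernel of $V_1\longrightarrow A^{p^a}$ has rank $l-1$, and its total Chern class is numerically $(1+p^ah_j)^{-1}$. Hence $h_j^l\equiv0$ on $N_1$, which contradicts \eqref{eq:dominant}.

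Now let $\SL\subset\Sym^e(B^{\oplus s})$ be a saturated subsheaf of rank one. It is a line bundle. Let $c\ge1$ be the smallest integer for which the comultiplication
$$\SL\longrightarrow\Sym^{e-c}(B^{\oplus s})\otimes\Sym^c(B^{\oplus s})$$
is nonzero; it is nonzero for $c=e$. By coassociativity and the minimality of $c$, the polynomials that occur in the second factor are additive. Thus $c=p^a$, and they lie in the subbundle $(B^{\oplus s})^{(p^a)}$ spanned by $p^a$-th powers. Using $B\subset E_0$ in the first factor, we obtain a nonzero homomorphism
$$\SL\otimes\Sym^{e-c}(E_0^{\oplus s})^\vee\longrightarrow B^{(p^a)}\,.$$
The bundle $\Sym^{e-c}(E_0^{\oplus s})$ is nef with $c_1\equiv0$, so its dual is nef. If $\deg\SL\ge0$, then the image has nonnegative degree, contrary to the first paragraph.
\end{proof}

For a representation $R$ of $G$, let $R(\SA_y)$ denote the vector bundle associated with $R$ and the $G$-torsor of the Azumaya algebra $\SA_y$. For a vector bundle $V$ of rank $n$, put $R(V)=R(\End V)$. If $R$ is defined over $\FF_p$, then $R(V)^{(p)}=R(V^{(p)})$. The next proof follows the classical argument by which curvature restricts the flat subbundles of a variation of Hodge structure.

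\begin{proposition}\label{prop:monodromy}
Assume \eqref{eq:dominant}, and assume that the homomorphism $T_N\longrightarrow\nu^*T_j$ is generically surjective. Let $R$ be a representation of $G$, defined over $\FF_p$, with $R^G=0$. Then, for all but finitely many $y\in X^\circ(k)$, every subsheaf of rank one of $\nu^*R(\SA_y)$ has negative degree.
\end{proposition}

\begin{proof}
The set of points $y$ for which there is a subsheaf of rank one and nonnegative degree is closed. This follows from Grothendieck's boundedness lemma and the properness of the Quot scheme, as in the proof of \cite[Proposition 2.3.1]{HL10}. So it suffices to prove the assertion for one point, and we take $y=\tau^{-m}x_j$ with $m$ large. If $\epsilon_j=-1$, we compose $R$ with the automorphism $g\mapsto(g^{-1})^t$ of $G$. The bundle in question is then $R(E_{-m})$.

Suppose that it has a saturated subsheaf of rank one and nonnegative degree, and let $\SL\subset R(H)$ be its pullback by the $q^m$-Frobenius. Let $R'\subset R$ be the smallest subrepresentation such that $\SL\subset R'(H)$.

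The weights of $R'$ are vectors $\chi\in\ZZ^n$ with coordinate sum zero. They are permuted by the symmetric group, and they are not all zero because $R^G=0$. Let $-c<0$ be the smallest coordinate of a weight. Let $a_0\in P$ be the first coordinate line, and let $R'_{a_0}$ be the sum of the weight spaces with $\chi_1>-c$. This proper subspace is preserved by the stabilizer of $a_0$. Its translates $R'_a$, for $a\in P$, define a subbundle $R'_A\subset R'(H)$.

The stabilizer acts on $R'/R'_{a_0}$ through its Levi quotient. After tensoring with $\det^c$, we get a representation of $\GL_1\times\GL_{n-1}$ on which $\GL_1$ acts trivially, and whose weights have nonnegative coordinates with sum $nc$. Its composition factors are therefore polynomial representations of $\GL_{n-1}$ of degree $nc$. Each of them embeds, by matrix coefficients, in the space of polynomials of degree $nc$ on $\op{Mat}_{n-1}$. Consequently, $(R'(H)/R'_A)\otimes(\det H)^c$ has a filtration whose quotients embed in $\Sym^{nc}(B^{\oplus(n-1)})$. Since $c_1(H)\equiv0$, Lemma \ref{lemma:negative} gives
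\begin{equation}\label{eq:contained}
\SL\,\subset\, R'_A\,.
\end{equation}

Let $v\in N$ be a general point. Trivialize $H$ on $\wh N_v$ by a parallel frame whose first vector spans $A_v$, and let $w\in R'$ span the fiber $\SL_v$. As $\SL$ is a pullback by the $q^m$-Frobenius, it is spanned by the constant vector $w$ modulo $\mathfrak m_v^{q^m}$. The period map $\wh N_v\longrightarrow\wh P_{a_0}$ has a section, because its differential is surjective. So \eqref{eq:contained} shows that the section
$$a\longmapsto w\bmod R'_a$$
of the bundle on $P$ with fibers $R'/R'_a$ vanishes to order at least $q^m$ at $a_0$. On the standard affine chart, trivialize this bundle by the action of the translation group. The section is then a polynomial whose degree is at most the largest difference between the first coordinates of two weights of $R$. If $q^m$ exceeds this number, the section vanishes identically.

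Hence $w$ lies in the proper subrepresentation $R''=\bigcap_{a\in P}R'_a$ of $R'$. As $v$ is general, $\SL\subset R''(H)$. This contradicts the minimality of $R'$.
\end{proof}

Let $\wh G$ be the completion of $G$ at the identity.

\begin{lemma}\label{lemma:formal}
Let $K\subsetneq\wh G$ be a formally smooth closed formal subgroup. Then $K$ preserves a line in a representation $R$ of $G$ which is defined over $\FF_p$ and satisfies $R^G=0$.
\end{lemma}

\begin{proof}
It suffices to find a line which is preserved by $K$ but not by $G$, in some representation $R_0$ defined over $\FF_p$. Indeed, $R=R_0/R_0^G$ then has the required properties, because $G$ has no nontrivial homomorphism to the additive group. We may assume that $K$ is not trivial.

Let $I$ be the ideal of $K$ in the local ring $(\wh\SO_G,\mathfrak m)$. Its image in $\wh\SO_G/\mathfrak m^s$ is preserved by the conjugation action of $K$. If for some $s$ it is not preserved by $G$, then its top exterior power is a line as required. Otherwise $G$ normalizes $K$, and we shall deduce that $K=\wh G$.

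The Lie algebra of $K$ is a nonzero $G$-stable subspace of $\mathfrak{pgl}_n$. It is not contained in the Lie algebra of the diagonal torus $T$, since no nonzero element of the latter is killed by all the roots. So it contains a root space, and hence all of them. Thus $T$ acts trivially on the conormal space $I/\mathfrak mI$, and $I$ is generated by $T$-invariant elements of $\mathfrak m$. These vanish on the completions of the upper and lower triangular unipotent subgroups, so $K$ contains both completions. For each root $\beta$, with root subgroup $x_\beta$, we have
$$x_\beta(a)\,x_{-\beta}(b)\,=\,x_{-\beta}\Big(\frac{b}{1+ab}\Big)\,\beta^\vee(1+ab)\,x_\beta\Big(\frac{a}{1+ab}\Big)\,.$$
Hence the completion of each coroot $\beta^\vee$ factors through $K$. The product of the simple coroots is an isogeny onto $T$, so $K$ contains the completion of $T$. Therefore $K=\wh G$.
\end{proof}

We can now prove the vanishing theorem. The use of an algebraic subvariety of the frame bundle which contains a leaf, and of its formal stabilizer, is modeled on the differential proof of the Ax--Schanuel theorem in \cite{BCFN21}.

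\begin{theorem}\label{thm:basic}
Let $W$ be a $G$-equivariant vector bundle on $P$. Suppose that the group of homotheties $\mathbb G_m$ of an affine chart of $P$ acts on the fiber of $W$ at the origin with nonzero weights. Then every basic section of $W_i$ is zero.
\end{theorem}

\begin{proof}
Let $t$ be a basic section, and let $\SP\longrightarrow M$ be the $G$-torsor of isomorphisms $\PP(H_i)\cong P$. A point $v\in\SP(\Lambda)$ over $z\in M(\Lambda)$ determines the point $b(v)=v(A_{i,z})\in P(\Lambda)$. It also determines a formal section $t_v$ of $W$ along $b(v)$, namely the one whose pullback by $v\circ u_{i,z}$ is $t$. By (P1), this section exists for every $\Lambda$, and its jets depend algebraically on $v$. We have $t_{gv}=g\cdot t_v$ for $g\in G(\Lambda)$.

Fix $v_0\in\SP(k)$, and put $b_0=b(v_0)$ and $t_0=t_{v_0}$. It suffices to show that $t_0(b_0)=0$. Let $V\subset\SP$ be the closed subscheme defined by the conditions $b(v)=b_0$ and $t_v=t_0$. Let $K_0\subset\wh G$ be the stabilizer of $t_0$, and let $K=(K_0)_{\op{red}}$.

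Take any $v\in V(k)$, lying over $z\in M(k)$. Parallel transport of $v$ identifies $\wh\SP_v$ with $\wh G\times\wh M_z$. By (P2), the point $(g,\tilde z)$ has base point $g\cdot v(u_{i,z}(\tilde z))$ and formal section $g\cdot t_0$. So it lies in $V$ if and only if $g\in K_0$ and $v(u_{i,z}(\tilde z))=g^{-1}b_0$. By Proposition \ref{prop:KS}, the projection to $\wh G$ and the period maps $u_{j,z}$ with $j\ne i$ give an isomorphism
\begin{equation}\label{eq:V}
\wh V_v\,\cong\, K_0\times\Phi_{i,z}\,.
\end{equation}
Let $N_0$ be a connected component of the smooth locus of $V_{\op{red}}$. Its completion at any point $v$ is $K\times\Phi_{i,z}$. In particular $K$ is formally smooth, and so it is a formal subgroup of $\wh G$.

Choose a smooth projective variety $N$ with a dominant, generically \'etale rational map to $N_0$, such that the induced map $\nu:N\longrightarrow M$ is a morphism \cite[Theorem 4.1]{dJ96}. Since $r\ge2$, we can choose $j\ne i$. By \eqref{eq:V}, the homomorphism $T_N\longrightarrow\nu^*T_j$ is generically surjective, and $Y=\nu(N)$ satisfies the hypothesis of Lemma \ref{lemma:bott}. That lemma implies \eqref{eq:dominant}. Hence Proposition \ref{prop:monodromy} applies to $N$.

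Suppose that $K\ne\wh G$, and let $\ell\subset R$ be a line given by Lemma \ref{lemma:formal}. On $N_0\subset\SP$ the bundle $R(H_i)$ has a tautological trivialization, in which $\ell$ defines a line subbundle. On the completion of $N_0$ at a point, the tautological trivialization differs from a parallel one by a point of $K$. So this subbundle is parallel. By Lemma \ref{lemma:descent} it descends to $R(E_{i,-m})$ for every $m\geq 1$. We obtain saturated subsheaves of rank one
$$\SL_m\subset\nu^*R(E_{i,-m})\,,$$
and $\SL_m=\SL_{m+1}^{(q)}$ because the Frobenius of $N$ is flat. The degree of $\SL_m$ is divisible by all powers of $q$, so it is zero. As the points $\tau^{-m}x_i$ are distinct, this contradicts Proposition \ref{prop:monodromy}, applied to $R$ if $\epsilon_i=1$ and to its composition with $g\mapsto(g^{-1})^t$ if $\epsilon_i=-1$.

Therefore $K=\wh G$. In particular, $t_0(b_0)$ is fixed by the completion of a group of homotheties centered at $b_0$. A nontrivial character of $\mathbb G_m$ is nontrivial on the completion, so $t_0(b_0)=0$.
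\end{proof}

\section{The Torelli theorem and rigidity}\label{section:rigidity}

We return to two structures of shtuka variety on $M$, with the legs numbered as in Lemma \ref{lemma:splitting}. By Proposition \ref{prop:product}, $f_{i,z}$ is an isomorphism between the completions of $\PP(H_{i,z})$ and $\PP(H'_{i,z})$ at $A_{i,z}$ and $A'_{i,z}$.

\begin{theorem}\label{thm:period}
Each $f_{i,z}$ is the germ of a projective isomorphism. These isomorphisms define an isomorphism of algebra bundles
$$\theta_i:\End(H_i)\longrightarrow\End(H_i')$$
which is parallel on every $\wh M_z$.
\end{theorem}

\begin{proof}
Every invertible $1$-jet is the jet of a projective isomorphism, and a projective isomorphism is determined by its $2$-jet. So, if the first assertion fails for $i$, there is a smallest $m\ge2$ such that the $m$-jet of some $f_{i,z}$ is not projective.

For each $z$, choose a projective isomorphism $g_z$ with the same $(m-1)$-jet as $f_{i,z}$. Let $t(z)$ be the term of degree $m$ of $g_z^{-1}\circ f_{i,z}$. It lies in the fiber of $\Sym^m\Omega_i\otimes T_i$. If $m\ge3$, then $g_z$ is unique. If $m=2$, then $g_z$ is unique up to the transformations $w\mapsto w/(1+l(w))$ with $l$ linear, so $t(z)$ is well defined modulo the subbundle $\Omega_i$ formed by the quadratic maps $w\mapsto l(w)w$. Accordingly, put
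$$W=\Sym^m\Omega_P\otimes T_P\ \ \text{ if } m\ge3\,,\qquad W=(\Sym^2\Omega_P\otimes T_P)/\Omega_P\ \ \text{ if } m=2\,.$$
By (P1), $t$ is a regular section of $W_i$, and it is nonzero by the choice of $m$. By (P2), its value at an Artinian point $\tilde z$ of $\wh M_z$ is computed from the expansion of $f_{i,z}$ about $u_{i,z}(\tilde z)$. So $t$ is basic. The homotheties act on the fiber of $W$ with weight $1-m\ne0$. This contradicts Theorem \ref{thm:basic}.

Thus every $f_{i,z}$ is projective. These maps form an isomorphism $\PP(H_i)\longrightarrow\PP(H_i')$ by (P1), and it commutes with parallel transport by (P2).
\end{proof}

Replacing $\SE'$ by its dual changes all the signs $\epsilon_i'$ and leaves the bundles $E'_{i,m}$ unchanged. So from now on we assume that $\epsilon_1=\epsilon_1'$. Let $\tau'$ be the $q'$-Frobenius of $X'(k)$. Applying Lemma \ref{lemma:descent} to $\theta_1$, with $Q$ a common power of $q$ and $q'$, we obtain isomorphisms of algebra bundles on $M$
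\begin{equation}\label{eq:match}
\SA_{\tau^{-m}x_1}\,\cong\,\SA'_{(\tau')^{-m'}x_1'}\qquad\text{whenever } m,m'\ge1\text{ and } q^m=(q')^{m'}\,.
\end{equation}

\begin{lemma}\label{lemma:aut}
For all but finitely many $y\in X^\circ(k)$, the automorphism group scheme of the algebra bundle $\SA_y$ is trivial.
\end{lemma}

\begin{proof}
Let $R_0$ be the space of linear endomorphisms of $\op{Mat}_n$. Apply Proposition \ref{prop:monodromy} with $N=M$ and $R=R_0/R_0^G$. For almost all $y$ we get $H^0(M,R(\SA_y))=0$, so $H^0(M,R_0(\SA_y))=R_0^G$. This remains true after tensoring with any $k$-algebra. Hence an automorphism of $\SA_y$, over any $k$-algebra, is locally given by a point of $G$ which commutes with $G$. The center of $G$ is trivial as a group scheme.
\end{proof}

\begin{lemma}\label{lemma:point}
Let $m\ge1$ and $y'\in (X')^\circ(k)$. If $\SA_{\tau^{-m}x_i}\cong\SA'_{y'}$, then $y'=(\tau')^{-m'}x_i'$ for an integer $m'$ with $(q')^{m'}=q^m$. The same holds with the two structures interchanged.
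\end{lemma}

\begin{proof}
For a vector bundle $V$ on $M$, let $s_i(V)\in[0,\infty]$ be the infimum of the $s\in\QQ_{\ge0}$ for which the twist $V\langle sh_i\rangle$ is nef. We have $s_i(V^{(p)})=p\,s_i(V)$. As $h_i\equiv h_i'$, this invariant is the same for the two structures.

The bundle $B_j\otimes\det B_j^\vee=\bigwedge^{n-2}B_j^\vee$ is nef. So, by \eqref{eq:seq} and \eqref{eq:chern}, the twists $H_j\langle h_j\rangle$ and $H_j^\vee\langle h_j\rangle$ are nef, and $s_j(\End H_j)\le2$. On the other hand, $T_j$ is a quotient of $\End H_j$. If $(\End H_j)\langle sh_i\rangle$ is nef, then $(n-1)sh_i-nh_j$ is nef. Intersecting with $\alpha_j$, we find that $i=j$ and $s>1$. Hence
$$1\le s_j(\End H_j)\le2\,,\qquad s_i(\End H_j)=\infty\quad\text{for } i\ne j\,.$$

It follows that $s_i(\SA'_{y'})=q^{-m}s_i(\End H_i)$ is positive and finite. So $\SA'_{y'}$ is not nef, and Lemma \ref{lemma:flat} shows that $y'=(\tau')^{-m'}x'_j$ for some $j$ and some $m'\ge1$. By Theorem \ref{thm:period},
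$$s_i(\SA'_{y'})\,=\,(q')^{-m'}s_i(\End H'_j)\,=\,(q')^{-m'}s_i(\End H_j)\,.$$
Therefore $j=i$ and $(q')^{m'}=q^m$.
\end{proof}

We also write $\varphi$ for the map ${}^\tau\SA\dashrightarrow\SA$ given by conjugation by $\varphi$.

\begin{theorem}\label{thm:torelli}
We have $q=q'$, and there is an isomorphism $\sigma:X\longrightarrow X'$ over $\FF_q$ with $\sigma(x_i)=x_i'$ for all $i$. Moreover, there are a dense open subset $U\subset X$ and an isomorphism of algebras
$$\iota:\SA|_{U\times M}\longrightarrow\sigma^*\SA'|_{U\times M}$$
such that $\iota\circ\varphi=\varphi'\circ{}^\tau\iota$.
\end{theorem}

\begin{proof}
Remove from $X^\circ_k$ and $(X')^\circ_k$ the finite sets of Lemma \ref{lemma:aut}. Over the product of the resulting open sets, consider the functor of algebra isomorphisms $\SA_y\longrightarrow\SA'_{y'}$. As $M$ is projective, it is represented by a scheme $I$ of finite type. By Lemma \ref{lemma:aut}, the map $I\longrightarrow X_k\times_kX'_k$ is a monomorphism.

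The image of $I$ is constructible, and it contains infinitely many of the points in \eqref{eq:match}. By Lemma \ref{lemma:point} it has at most one point over each $\tau^{-m}x_1$ with $m\geq 1$, so it is not dense. Hence some irreducible component $Z$ of its closure is a curve that dominates both factors. All but finitely many points of $Z$ lie in the image of $I$.

For every $i$ and every large $m$, Lemma \ref{lemma:point} now shows that the fiber of $Z$ over $\tau^{-m}x_i$ consists of the single point $(\tau^{-m}x_i,(\tau')^{-m'}x'_i)$, where $(q')^{m'}=q^m$. So $q^m$ is a power of $q'$ for all large $m$, and therefore $q$ is a power of $q'$. By symmetry $q=q'$, and then $m=m'$. The points $(\tau^{-m}x_i,\tau^{-m}x_i')$ with $m$ large are dense in $Z$. Hence $Z$ is stable under Frobenius. It follows that $Z$ is defined over $\FF_q$ and contains all the points $(x_i,x_i')$.

Let $C$ be the normalization of $Z$ over $\FF_q$, with projections $f:C\longrightarrow X$ and $f':C\longrightarrow X'$. Each projection has infinitely many fibers consisting of one point, so it is purely inseparable. The function fields of $X$ and $X'$ generate that of $C$, so they cannot both consist of $p$-th powers. Thus one of the projections has degree one. Let $w_i\in C(k)$ be the unique point over $(x_i,x_i')$.

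A dominant monomorphism of finite type to an integral curve is an isomorphism over a dense open subset. So $I$ provides an isomorphism of algebras $\iota:f^*\SA\longrightarrow(f')^*\SA'$ over the product of a dense open subset of $C_k$ with $M$. By Lemma \ref{lemma:aut} it is unique, and hence
\begin{equation}\label{eq:commute}
\iota\circ\varphi\,=\,\varphi'\circ{}^\tau\iota\,.
\end{equation}
Let $\Sigma\subset C(k)$ be the finite set of points $w$ such that $\iota$ or $\iota^{-1}$ has a pole along $\{w\}\times M$. The corresponding set for ${}^\tau\iota$ is $\tau\Sigma$. If $\tau w$ is not one of the points $w_i$, then \eqref{eq:commute} shows that $w\in\Sigma$ if and only if $\tau w\in\Sigma$. By \eqref{eq:general}, an infinite $\tau$-orbit contains at most one $w_i$. So, if such an orbit met $\Sigma$, it would meet it in an infinite set. Therefore $\Sigma$ lies over finitely many closed points of $C$. By Hartogs' theorem, $\iota$ is an isomorphism over the complement of these points.

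In particular, $\iota$ and ${}^\tau\iota$ are isomorphisms near $\{w_1\}\times M$. Conjugation by $\varphi$ has a simple pole along $\{x_1\}\times M$, and similarly for $\varphi'$. So the two sides of \eqref{eq:commute} have poles of orders $\deg f$ and $\deg f'$ along $\{w_1\}\times M$. Hence $\deg f=\deg f'=1$, and we take $\sigma=f'\circ f^{-1}$.
\end{proof}

\begin{theorem}\label{thm:main}
Let $\Psi:M\dashrightarrow M'$ be a birational map between shtuka varieties over $k$. Then $\Psi$ is an isomorphism, $q=q'$, $n=n'$ and $r=r'$. After renumbering the legs, and replacing $\SE'$ by its dual if necessary, there are an isomorphism $\sigma:X\longrightarrow X'$ over $\FF_q$ with $\sigma(x_i)=x_i'$, an isomorphism $D\cong\sigma^*D'$ and a shtuka $\SL$ of rank one over $M$ such that $(\sigma\times\Psi)^*\SE'$ is isogenous to $\SE\otimes\SL$. If $n\ge3$, then $\epsilon_i=\epsilon'_i$ for all $i$, and $\SL$ has no legs.
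\end{theorem}

\begin{proof}
By Corollary \ref{cor:birational}, Lemma \ref{lemma:splitting} and Theorem \ref{thm:torelli}, we may assume that $M=M'$, $X=X'$, $n=n'$ and $x_i=x'_i$, and that we are given $\iota$ as in Theorem \ref{thm:torelli}.

Fix $z\in M(k)$ and a closed point $v$ of $X$. No leg lies over $v$. By Lang's theorem, the completion at $v$ of the shtuka over $z$ is isomorphic to $\SD_v\wh\otimes k$, with $\varphi$ given by the Frobenius of $k$. Hence the ring of $\varphi$-invariants in $\SA|_{X\times\{z\}}\otimes(F_v\wh\otimes k)$ is isomorphic to $D_v$. The same holds for $\SA'$, so $\iota$ gives an isomorphism of $F_v$-algebras $D_v\cong D_v'$ for every $v$. By the Albert--Brauer--Hasse--Noether theorem, $D\cong D'$. Fix such an isomorphism, and shrink $U$ so that $U\subset X^\circ$ and $\SD=\SD'$ on $U$.

Over $U\times M$, both $\SE$ and $\SE'$ are invertible $(\SA,\SD)$-bimodules. So the sheaf $\SL$ of bimodule homomorphisms $\SE\longrightarrow\SE'$ is a line bundle, and
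\begin{equation}\label{eq:isogeny}
\SE\otimes\SL\,\cong\,\SE'\qquad\text{on } U\times M\,.
\end{equation}
As $\iota$ commutes with $\varphi$, there is a unique isomorphism $\psi:{}^\tau\SL\longrightarrow\SL$ away from the legs for which \eqref{eq:isogeny} carries $\varphi\otimes\psi$ to $\varphi'$. Extend $\SL$ to a line bundle on the smooth variety $X\times M$. The determinant of $\varphi$ has order $n\epsilon_i$ along $\{x_i\}\times M$, so $\psi$ has order $(\epsilon'_i-\epsilon_i)/n$ there. This number is an integer, and hence it is zero if $n\ge3$.

Let $v$ be a closed point of $X\setminus U$. Over $v$, the determinants of $\varphi$ and $\varphi'$ are invertible. So, over $v$, the divisor $n^2\op{div}(\psi)$ has the form $\tau\Delta-\Delta$, where $\Delta$ is the divisor of the determinant of \eqref{eq:isogeny}. Thus the orders of $\psi$ at the points of $X(k)$ over $v$ add up to zero. These points are permuted cyclically by $\tau$. Therefore we can make all these orders zero by twisting $\SL$ by a divisor supported over $v$. After doing so for each $v$, the pair $(\SL,\psi)$ is a shtuka of rank one, and \eqref{eq:isogeny} is the required isogeny.
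\end{proof}

For a closed point $v$ of $X$, the $\varphi$-invariants of the completion of $\SE$ at $v$ form a local system of free $\SD_v$-modules of rank one on $M$. Together these local systems define the representation $\rho:\pi_1(M)\longrightarrow(D\otimes_F\Ad)^\times$, up to conjugation.

\begin{corollary}\label{cor:main}
The $k$-algebra $k(M)$ determines $q$, the curve $X/\FF_q$ with its set of legs, and the pair $\{D,D^{\op{op}}\}$. In the situation of Theorem \ref{thm:main}, there are $g\in(D\otimes_F\Ad)^\times$ and a character $\chi:\pi_1(M)\longrightarrow\Ad^\times$ such that $\rho'\circ\Psi_*=\chi\cdot g\rho g^{-1}$.
\end{corollary}

\begin{proof}
The first assertion is contained in Theorem \ref{thm:main}. Let $\chi$ be the monodromy character of $\SL$. For every $v$, the isogeny identifies the local systems of $\SE\otimes\SL$ and $\SE'$ after tensoring with $F_v$. In the chosen bases this identification is an element $g_v\in D_v^\times$, and $g_v\in\SD_v^\times$ for $v\in U$. Take $g=(g_v)_v$.
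\end{proof}

\begin{remark}
{\rm A curve over $\FF_q$ has finitely many automorphisms. So, for a given $X$, each birational class of shtuka varieties occurs for only finitely many tuples of legs satisfying \eqref{eq:general}. Birational maps cannot be replaced by universal homeomorphisms in Theorem \ref{thm:main}, because a partial Frobenius morphism replaces one leg $x_i$ by $\tau x_i$ and fixes the others. Our proof uses the projectivity of $M$ and condition \eqref{eq:general} throughout. It does not cover non-proper moduli spaces, such as those for the split group $\GL_n$, or legs in $X(\overline{\FF}_q)$.}
\end{remark}

\end{document}
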